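\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\h}{\mathbf h}
\newcommand{\e}{\mathbf e}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gcd}{gcd}

\begin{document}

\title{Blow-ups and the geometric sieve for flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish Ekedahl's geometric sieve for rational points of bounded height on every generalised flag variety over a number field. For these varieties we deduce Huang's purity principle, and the positive density of locally soluble fibres conjectured by Loughran. In Picard rank one the sieve saves a power, and it yields the Batyrev--Manin conjecture on arbitrary smooth blow-ups, for an open cone of ample heights.
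\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Ekedahl \cite{E} says that few lattice points in a large box fall into a given subvariety of codimension $2$ modulo a large prime. The primes may be far larger than the box, and so the result lies beyond equidistribution in residue classes. It is known as the geometric sieve, and its standard quantitative form is due to Bhargava \cite[Thm.~3.3]{Bh}.

The sieve allows one to impose infinitely many local conditions at once. Poonen and Stoll \cite{PS} used it to find the density of hyperelliptic curves with odd Jacobian. Bright, Browning and Loughran \cite{BBL} used it to count the everywhere locally soluble members of a family over $\PP^n$.

Much less is known when the points are confined to a variety. Browning and Heath-Brown \cite{BHB} have treated projective quadrics of rank at least $5$ over $\QQ$, and Cao and Huang \cite{CH} have treated affine quadrics. Huang \cite[Principle~1.3]{H} has proposed that equidistribution of rational points always survives the removal of a subset of codimension $2$. He proves this, through a geometric sieve, for split toric varieties over $\QQ$ with globally generated anticanonical bundle.

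We shall settle the case of generalised flag varieties, for which Manin's conjecture was first verified. Let $G$ be a connected semisimple group over a number field $k$, let $P$ be a parabolic $k$-subgroup, and put $X=G/P$. We do not assume that $G$ is split or quasi-split. Let $r$ be the rank of $\Pic X$, and let $H$ be the height given by an adelic metric on $-K_X$. Franke, Manin and Tschinkel \cite{FMT} showed that
\begin{equation}\label{FMT}
N(B)=\#\{x\in X(k):H(x)\le B\}\sim c_XB(\log B)^{r-1},
\end{equation}
with $c_X>0$.

Let $Z\subset X$ be closed, of codimension at least $2$. Fix a projective embedding of $X$, and forms $F_i$ of a common degree $e$, with integral coefficients, which cut out $Z$. If $x\in X(k_v)$ has homogeneous coordinates $\mathbf x$, put
\[
\lambda_v(x)=\log^+\frac{\max_i|x_i|_v^e}{\max_i|F_i(\mathbf x)|_v}\in[0,\infty].
\]
At a finite place, $\lambda_v(x)>0$ means that the reduction of $x$ lies on that of $Z$. We say that $x\in X(k)$ \emph{meets $Z$ beyond $M$} if this happens at a place of residue characteristic greater than $M$.

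\begin{theorem}\label{T1}
There exists $\eta>0$ such that, for all $B,M\ge3$, the number of $x\in X(k)$ with $H(x)\le B$ which meet $Z$ beyond $M$ is
\[
\ll\frac{B(\log B)^{r-1}}{M\log M}+
\begin{cases}
B^{1-\eta}&\text{if $r=1$,}\\
B(\log B)^{r-2}\log\log B&\text{if $r\ge2$.}
\end{cases}
\]
\end{theorem}

Here and below, $\eta$ and the implied constants may depend on $k$, $X$, the heights and the forms $F_i$.

The theorem follows from a result in which all the heights on $X$ are bounded separately. Let $D_1,\dots,D_r$ be the $k$-irreducible components of the complement of the open Bruhat cell. Their classes are base point free and form a basis of $\Pic X$, and $-K_X=\sum\kappa_jD_j$ with positive integers $\kappa_j$. Let $H_j$ be a height attached to $D_j$.

\begin{theorem}\label{T2}
Let $B_1,\dots,B_r,M\ge2$. Put $V=\prod B_j^{\kappa_j}$ and $B_{\min}=\min B_j$. There are $O(V)$ points $x\in X(k)$ with $H_j(x)\le B_j$ for all $j$, and the number of these which meet $Z$ beyond $M$ is
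\[
\ll\frac{V}{M\log M}+\frac{V\log V}{B_{\min}^{\eta}},
\]
for some fixed $\eta>0$.
\end{theorem}

No power saving is possible in Theorem \ref{T1} for general $r$. Take $X=\PP^1\times\PP^1$ over $\QQ$, with $Z=\{(0,0)\}$ and $M=B^{1/4}$. There are $\gg B$ points $(0,a/b)$ of height at most $B$ for which $a$ has a prime factor exceeding $M$. In this example the theorem is therefore sharp apart from the factor $\log\log B$. For quadrics over $\QQ$, the bound in \cite{BHB} has an explicit exponent, but an additional factor $B^\ve$ in both terms.

When $r=1$ we can also control the generalised greatest common divisor
\[
\Gcd_Z(x)=\exp\sum_v\lambda_v(x).
\]

\begin{theorem}\label{T3}
Suppose that $r=1$. There exists $\eta>0$ such that, for all $B,T\ge1$,
\[
\#\{x\in(X\setminus Z)(k):H(x)\le B,\ \Gcd_Z(x)\ge T\}\ll BT^{-\eta}.
\]
\end{theorem}

Pointwise bounds for $\Gcd_Z$ belong to Vojta's conjecture, as Silverman \cite{S} has explained. A proof of that conjecture was announced recently \cite{O}, but we make no use of it.

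\medskip

Our first application is to the conjecture of Batyrev and Manin \cite{BM}. Chambert-Loir and Tschinkel \cite{CLT} proved it, for all big line bundles, on certain blow-ups of projective space whose centre lies in a hyperplane. Such a blow-up retains a group action with a dense orbit. The next result allows any sequence of centres, at the cost of restricting the line bundle.

\begin{cor}\label{C1}
Suppose that $r=1$. Let $\pi:Y\to X$ be a birational morphism from a smooth projective variety, with exceptional prime divisors $E_1,\dots,E_t$. There exists $\theta\in(0,1)$ with the following property. Let $L$ be an adelically metrised line bundle on $Y$ such that
\[
aL=-\pi^*K_X-\sum_i\theta_iE_i
\]
in $\Pic Y\otimes\QQ$, with $a>0$ and $|\theta_i|<\theta$. Then there is a constant $c_L>0$ such that
\[
\#\Big\{y\in\Big(Y\setminus\bigcup_iE_i\Big)(k):H_L(y)\le B\Big\}\sim c_LB^a.
\]
\end{cor}

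These are the predicted powers of $B$ and $\log B$. Indeed $K_Y+aL$ is a positive combination of all the $E_i$, and so lies in the interior of a face of the effective cone of codimension $1$. The conditions on $L$ define an open cone containing the nef class $-\pi^*K_X$, and this cone therefore meets the ample cone. For example, $Y$ may be the plane blown up in any finite set of points, or a Grassmannian blown up along any smooth subvariety. The corollary does not reach the anticanonical height of a non-trivial blow-up. It is proved in Section \ref{s:blow}, where $c_L$ is given as an adelic integral.

\medskip

We return to arbitrary $r$. Let $\mu=\prod_v\mu_v$ be the Tamagawa measure on $X(\mathbf A_k)$ attached to $H$, normalised so that each $\mu_v$ is a probability measure. By Peyre \cite[Cor.~6.2.17]{P1} (see also \cite[\S3.2]{P2}),
\begin{equation}\label{Peyre}
\lim_{B\to\infty}\frac{\#\{x\in X(k)\cap\Omega:H(x)\le B\}}{N(B)}=\mu(\Omega)
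\end{equation}
whenever $\Omega\subset X(\mathbf A_k)$ has boundary of measure zero. We extend this to infinitely many local conditions.

\begin{cor}\label{C2}
For each place $v$ let $\Omega_v\subset X(k_v)$ have boundary of measure zero. Suppose that $\Omega_v$ contains $\{x:\lambda_v(x)=0\}$ for almost all $v$. Then \eqref{Peyre} holds for $\Omega=\prod_v\Omega_v$. The limit is positive if every $\mu_v(\Omega_v)$ is positive.
\end{cor}

On taking $\Omega_v=\{x:\lambda_v(x)=0\}$ for almost all $v$, one obtains equidistribution in the adelic space of $X\setminus Z$. This is Huang's principle for $X$.

\medskip

The last application is to a conjecture of Loughran \cite[Conj.~1.7]{L}, which predicts a positive proportion of locally soluble fibres in a family that is split in codimension $1$. (A scheme over a field is split if some open subscheme is geometrically integral.) The papers \cite{BBL,BHB,H} confirm this over projective spaces, and over the quadrics and toric varieties mentioned above.

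\begin{cor}\label{C3}
Let $f:W\to X$ be a dominant morphism with geometrically integral generic fibre, where $W$ is smooth, projective and geometrically integral. Suppose that $W(\mathbf A_k)\neq\emptyset$ and that the fibre over every point of codimension $1$ is split. Then
\[
\lim_{B\to\infty}\frac{\#\{x\in X(k):H(x)\le B,\ f^{-1}(x)(\mathbf A_k)\ne\emptyset\}}{N(B)}
=\prod_v\mu_v\big(f(W(k_v))\big)>0.
\]
\end{cor}

The proofs take place on the open cell, which is a unipotent group. We sort its rational points into orbits under dilation, and discard those satisfying a short linear relation. This step is a nilpotent version of the lattice covering in \cite[\S4]{BHB}. The orbits are no longer lattices, and so the affine sieve does not apply to them. Instead we compare a point with $N$ of its dilates. The corresponding $N$ copies of $Z$ lie on a hypersurface of degree $O(\sqrt N)$, which leaves too few primes for many of the dilates to meet $Z$. Parameter counts of this kind have been used to bound greatest common divisors by Garcia-Fritz and Pasten \cite{GFP} and by Barrios \cite{Ba}.

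\section{The geometric sieve for nilmanifolds}\label{s:nil}

Throughout the paper, $\eta$ denotes a small positive constant which may decrease from one occurrence to the next.

Let $\mathfrak u=\mathfrak u_1\oplus\dots\oplus\mathfrak u_s$ be a graded Lie algebra over $\QQ$, of dimension $n\ge2$, which is generated by $\mathfrak u_1$. Choose a graded basis, with weights $a_1,\dots,a_n$, and use it to identify $U=\exp\mathfrak u$ with $\mathbb A^n$. After multiplying the basis by a suitable integer, we may assume that the Baker--Campbell--Hausdorff formula has integer coefficients. Thus $u^{-1}=-u$, and $(uv)_i-u_i-v_i$ is an integer polynomial in the coordinates of weight less than $a_i$. The dilations
\[
\delta_\rho(u)=(\rho^{a_1}u_1,\dots,\rho^{a_n}u_n)
\]
are endomorphisms, $\Gamma=\ZZ^n$ is a subgroup, and $du$ is a Haar measure.

Put $\cF=[0,1)^n$. By induction on the weight, each $u\in U(\RR)$ is uniquely a product $[u]\{u\}$ with $[u]\in\Gamma$ and $\{u\}\in\cF$. For $u\in U(\QQ)$ let $q(u)$ be the least positive integer $q$ with $\delta_qu\in\Gamma$. It depends only on $\Gamma u$, and $p\nmid q(u)$ if and only if $u\in\ZZ_p^n$.

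Write $\bar u$ for the vector of coordinates of weight $1$. We call $x\in U(\QQ)$ \emph{$Q$-irrational} if $\h\cdot\bar x\notin\ZZ$ for all integer vectors $\h$ with $0<|\h|\le Q$, where $|\cdot|$ is the supremum norm.

Fix $x\in U(\QQ)$ and put $q=q(x)$. The coordinates of $\delta_{\rho'}(x)\delta_\rho(x)^{-1}$ are polynomials in $\rho,\rho'$, with coefficients in $q^{-s}\ZZ$, which vanish for $\rho=\rho'$. Hence $\{\delta_\rho x\}$ depends only on the integer $\rho$ modulo $q^s$. The \emph{random point attached to $x$} is
\[
y=\{\delta_\rho x\},\qquad\text{with $\rho$ uniform in $\ZZ/q^s\ZZ$.}
\]
Its coordinates lie in $q^{-s}\ZZ$. If $d$ is coprime to $q$, then $\{\delta_dy\}=\{\delta_{d\rho}x\}$ has the same distribution as $y$.

\begin{lemma}\label{main}
Let $f_1,f_2\in\ZZ[u_1,\dots,u_n]$ be non-zero and coprime over $\QQ$. Let $Q\ge1$ and $M\ge2$, and suppose that $x$ is $Q$-irrational. Then the probability that $f_1(y)\equiv f_2(y)\equiv0\pmod p$ for some prime $p>M$ with $p\nmid q$ is
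\[
\ll\frac1{M\log M}+\frac{\log 2q}{Q^\eta}.
\]
The constants depend only on $U$ with its coordinates, and on $f_1,f_2$.
\end{lemma}

We need two preparatory results.

\begin{lemma}\label{cells}
There exists $c\in(0,1)$, depending only on $U$, for which the following hold whenever $x$ is $Q$-irrational. Put $\sigma=\sum a_i$, and let $d\le Q^c$ be a positive integer.
\begin{enumerate}
\item[(i)] Each cell $\delta_d^{-1}(\gamma\cF)$, with $\gamma\in\Gamma$, contains $y$ with probability $O(d^{-\sigma})$.
\item[(ii)] If $\gcd(d,q)=1$, each residue class modulo $d$ contains $y$ with probability $O(d^{-n})$.
\item[(iii)] If $f\in\QQ[u]$ is non-zero of degree at most $D$, then
\[
\Prob(f(y)=0)\ll DQ^{-c}\log2q.
\]
\end{enumerate}
The implied constants depend only on $U$ with its coordinates.
\end{lemma}

\begin{proof}
The sequence $\rho\mapsto\delta_\rho x$ is polynomial for the lower central series, and the horizontal characters of $\Gamma\backslash U(\RR)$ are the maps $u\mapsto\h\cdot\bar u$. For this sequence the theorem of Green and Tao \cite[Thm.~2.9]{GT} reads as follows. Suppose that $0<\ve<1/2$, and that the mean of a Lipschitz function $\Phi$ over the first $N$ terms differs from $\int\Phi$ by more than $\ve\|\Phi\|_{\rm Lip}$. Then there exists $\h$ with $0<|\h|\ll\ve^{-O(1)}$ such that $\h\cdot\bar x$ is within $O(\ve^{-O(1)}/N)$ of an integer. Letting $N\to\infty$ through multiples of $q^s$, we obtain
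\begin{equation}\label{GT}
\mathbb E\,\Phi(y)=\int\Phi+O(Q^{-c_0}\|\Phi\|_{\rm Lip})
\end{equation}
for some $c_0\in(0,1)$.

If the cell in (i) meets $\cF$, then $\delta_d^{-1}\gamma=O(1)$. Fix a smooth compactly supported function $\chi\ge1_\cF$, and put
\[
\Phi(u)=\sum_{\gamma'\in\Gamma}\chi\big(\gamma^{-1}\delta_d(\gamma'u)\big).
\]
This majorises the indicator function of the cell, and has integral $O(d^{-\sigma})$. Boundedly many terms are non-zero at any point, and their derivatives along the left-invariant basis fields are $O(d^s)$. Hence (i) follows from \eqref{GT}, with $c=c_0/(\sigma+s)$.

For (ii) we may replace $y$ by $\{\delta_dy\}=\gamma^{-1}\delta_d(y)$, where $\gamma=[\delta_dy]$. Since $\delta_dy\equiv0\pmod d$, this point is congruent to $-\gamma$. We have $\gamma_i\ll d^{a_i}$, so that a residue class contains $O(d^{\sigma-n})$ possible values of $\gamma$. Now apply (i).

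Part (iii) is trivial unless $Q^c$ exceeds a large multiple of $\log2q$. In that case Chebyshev's estimates give a prime $p\nmid q$ in $(Q^c/2,Q^c]$. We scale $f$ to be integral and primitive. It then has at most $Dp^{n-1}$ zeros modulo $p$, and we apply (ii).
\end{proof}

\begin{lemma}\label{aux}
Let $R\ge2$, and suppose that we are given $N\ge1$ maps of the form $g(u)=w^{-1}\delta_\ell(u)$, where $\ell\le R$ is a positive integer and $w\in\Gamma$ has $|w|\ll R^s$. There is a non-zero $F\in\ZZ[u]$, with degree $O(\sqrt N)$ and coefficients of size $R^{O(\sqrt N)}$, which has the following property. If $p>R$ is a sufficiently large prime, and $u\in\ZZ_p^n$ satisfies
\[
f_1(g(u))\equiv f_2(g(u))\equiv0\pmod p
\]
for one of the maps $g$, then $p\mid F(u)$.
\end{lemma}

\begin{proof}
Take a Gr\"obner basis over $\QQ$ for $(f_1,f_2)$, with respect to an order refining the degree, and scale it to lie in $\mathfrak a=(f_1,f_2)\ZZ[u]$. Let $a$ be the product of its leading coefficients. We can give the variables positive integer weights so that each leading monomial is heavier than the other monomials in its polynomial. Each step of the division algorithm then lowers the weight.

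By induction on this weight, if $\mathfrak m$ is a monomial of degree at most $D$, then $a^{CD}\mathfrak m$ is congruent modulo $\mathfrak a$ to an integer combination of standard monomials of degree at most $D$, with coefficients $\exp O(D)$. Here $C$ is a fixed integer. There are $O(D^{n-2})$ such standard monomials, because $f_1=f_2=0$ has codimension at least $2$.

Now let $F$ have degree at most $D$ and undetermined coefficients. For each map $g$ put
\[
F_g(u)=\ell^{sD}F\big(\delta_\ell^{-1}(wu)\big),
\]
so that $F_g(g(u))=\ell^{sD}F(u)$. This polynomial has degree at most $sD$, and its coefficients are integer linear forms in those of $F$, of size $R^{O(D)}$. We require each $a^{CsD}F_g$ to reduce to zero. This gives $O(ND^{n-2})$ linear equations, with integer coefficients of size $R^{O(D)}$, in more than $D^n/n!$ unknowns.

If $D$ is a large multiple of $\sqrt N$, there are at least twice as many unknowns as equations. Siegel's lemma then gives a non-zero solution of size $R^{O(D)}$. We have $a^{CsD}F_g\in\mathfrak a$, and the assertion follows for all $p>\max(R,|a|)$.
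\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Let $Z_0$ be the variety $f_1=f_2=0$. It has $O(p^{n-2})$ points modulo $p$. By Lemma \ref{cells}(ii), the primes $M<p\le Q^c$ therefore contribute $O(1/(M\log M))$.

Call a point \emph{bad} if it lies on $Z_0$ modulo some prime $p>Q^c$ with $p\nmid q$, and let $\beta$ be the probability that $y$ is bad. Put $N=\lfloor Q^\ve\rfloor$, for a small constant $\ve>0$. We shall show that $\beta\ll N^{-1/4}$ when $Q$ is large and $\log2q\le N^{1/4}$. This will suffice, since the lemma is otherwise trivial with $\eta=\ve/4$.

Let $c'$ be the exponent in Lemma \ref{cells} for the group $U^n$, and set
\[
J=N^{\lceil(n+2)/c'\rceil},\qquad R=(NJ)^{2n}.
\]
We take $\ve$ so small that $Q^c$ exceeds each of the fixed powers of $R$ occurring below.

Choose distinct primes $\ell_1,\dots,\ell_N\le R$, not dividing $q$, such that no $n$ of them satisfy a non-trivial linear relation with integer coefficients of size at most $J$. They can be chosen one at a time, since at each stage only $O(N^{n-1}J^n+\log2q)$ primes are excluded. Put
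\[
w_i=[\delta_{\ell_i}y],\qquad g_i(u)=w_i^{-1}\delta_{\ell_i}(u),\qquad y_i=g_i(y).
\]
Each $y_i=\{\delta_{\ell_i}y\}$ has the same distribution as $y$. Hence
\begin{equation}\label{mean}
N\beta=\mathbb E\,\#\{i:\text{$y_i$ is bad}\}.
\end{equation}

We first show that one prime can rarely account for $n$ of the indices. Fix a set $I$ of $n$ indices. The point $(\delta_{\ell_i}x)_{i\in I}\in U^n(\QQ)$ has the same value of $q$ as $x$. It is $J$-irrational, because $0<|\sum_{i\in I}\ell_i\h_i|\le nJR\le Q$ whenever the $\h_i$ have size at most $J$ and are not all zero. The random point attached to it is $(y_i)_{i\in I}$.

We have $g_i(yv)=y_i\delta_{\ell_i}(v)$. Thus if the varieties $g_i^{-1}(Z_0)$ with $i\in I$ have a common complex point, then $(y_i)_{i\in I}$ lies in the image of
\[
Z_0^n\times U\to U^n,\qquad((z_i),v)\mapsto\big(z_i\delta_{\ell_i}(v)^{-1}\big)_{i\in I}.
\]
This map is defined over $\QQ$, is independent of $y$, and has bounded degree. Its source has dimension at most $n^2-n$. The polynomials of degree at most $D$ on $U^n$ therefore pull back to a space of dimension $O(D^{n^2-n})$, uniformly in the $\ell_i$. It follows that a non-zero rational polynomial of bounded degree vanishes on the image. By Lemma \ref{cells}(iii), the probability of a common point, for at least one $I$, is
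\[
\ll N^nJ^{-c'}\log2q\le N^{-1}.
\]

Suppose that there is no such point. For each $I$, the polynomials $f_j\circ g_i$ with $i\in I$ and $j=1,2$ have bounded degree, integer coefficients of size $R^{O(1)}$, and no common zero. By the Nullstellensatz with bounded degrees, together with Cramer's rule, the ideal they generate in $\ZZ[u]$ contains a positive integer of size $R^{O(1)}$. This is less than $Q^c$. So each prime $p>Q^c$ with $p\nmid q$ makes at most $n-1$ of the $y_i$ bad.

Next we bound the number of primes. Divide $\cF$ into $R^{sn}$ cubes of side $R^{-s}$. If $u,u'$ lie in the same cube and $\ell\le R$, then $\delta_\ell(u^{-1}u')=O(1)$, whence
\[
[\delta_\ell u]^{-1}[\delta_\ell u']=\{\delta_\ell u\}\,\delta_\ell(u^{-1}u')\,\{\delta_\ell u'\}^{-1}=O(1).
\]
Each $w_i$ thus takes $O(1)$ values on a given cube, and altogether $O(N)$ maps $g_i$ arise from it. Lemma \ref{aux} attaches a polynomial $F$ to these maps, and so to the cube. By Lemma \ref{cells}(iii), the probability that $y$ is a zero of any of these polynomials is
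\[
\ll R^{sn}\sqrt N\,Q^{-c}\log2q\le N^{-1}.
\]

If this does not happen, take the polynomial $F$ for the cube containing $y$. Then $q^{s\deg F}F(y)$ is a non-zero integer, whose absolute value has logarithm
\[
\ll\sqrt N\log(qR)\ll N^{3/4}.
\]
It is divisible by every prime which makes some $y_i$ bad.

Outside an event of probability $O(1/N)$, there are therefore $O(N^{3/4})$ bad indices. Now \eqref{mean} gives $\beta\ll N^{-1/4}$, as required.
\end{proof}

\section{The geometric sieve for flag varieties: preliminaries}

It suffices to prove the three theorems for $k=\QQ$. Indeed the Weil restriction $X'=R_{k/\QQ}X$ is a flag variety, with $X'(\QQ)=X(k)$. Geometrically it is the product of the conjugates of $X$. Pulling back the conjugates of $D_j$ and $Z$ and taking unions, we obtain the boundary divisors $D'_j$ and a closed set $Z'$ of codimension at least $2$, all defined over $\QQ$. The numbers $r,\kappa_j$ are unchanged, and the heights change by bounded factors. For large $M$, a point which meets $Z$ beyond $M$ also meets $Z'$ beyond $M$. Finally $Z'(\QQ)=Z(k)$, and $\Gcd_Z\ll\Gcd_{Z'}^{O(1)}$ by the functoriality of local heights.

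So let $k=\QQ$. We may take $G$ to be adjoint. The unipotent radical $U$ of a parabolic subgroup opposite to $P$ is identified with the open cell by $u\mapsto uP$. Its Lie algebra has a standard grading over $\QQ$, generated in degree $1$ and induced by a cocharacter of $G$. We adopt the notation of Section \ref{s:nil}, noting that for $\rho\in\QQ^\times$ the dilation $\delta_\rho$ is induced by an element of $G(\QQ)$. (If $\dim X\le1$ then $Z$ is empty, and only \eqref{FMT} is needed.)

\begin{lemma}\label{charts}
There is a finite set $\cG\subset G(\QQ)$, with $X=\bigcup_{g\in\cG}g^{-1}U$, having the following property. For any prime $p$ and any $(\xi,\zeta)\in X(\RR)\times X(\QQ_p)$, some $g\in\cG$ satisfies $g\xi\in\cF$ and $g\zeta\in\ZZ_p^n$.
\end{lemma}

\begin{proof}
Fix $\xi_0\in X(\RR)$. Since $G(\QQ)$ is Zariski dense, there are finitely many $g_i\in G(\QQ)$, with $g_i\xi_0\in U(\RR)$, such that the sets $g_i^{-1}U$ cover $X$. By spreading out, the sets $g_i^{-1}\ZZ_p^n$ cover $X(\QQ_p)$ for almost all $p$. By compactness the same holds for every $p$, once $g_i$ is replaced by $\delta_dg_i$ for a sufficiently divisible integer $d$.

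On a neighbourhood of $\xi_0$ the points $g_i\xi$ are bounded in $U(\RR)$. The elements $[g_i\xi]^{-1}g_i$ thus form a finite set, which serves for this neighbourhood. The lemma follows, since $X(\RR)$ is compact.
\end{proof}

Let $\Lambda_j$ be the lattice of polynomials in $\ZZ[u]$ whose polar divisor on $X$ is at most $D_j$. It contains $1$. Since left translations and dilations preserve $D_j$, the lattice is stable under $\Gamma$ and has a basis of weighted homogeneous polynomials. For $u\in U(\QQ)$, let $q_j(u)$ be the least common denominator of the values of $\Lambda_j$ at $u$. Then
\begin{equation}\label{invariance}
q_j(\{\delta_\rho u\})=q_j(u)\qquad\text{if $\gcd(\rho,q(u))=1$.}
\end{equation}
As $D_j$ is base point free, we have $H_j(u)\asymp q_j(u)$ for $u\in\cF$. Moreover $H_j(gx)\asymp H_j(x)$ for $g\in\cG$. After enlarging the $B_j$ by a constant factor, we may therefore work with
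\[
\cS=\{u\in\cF\cap\QQ^n:q_j(u)\le B_j\text{ for all $j$}\}.
\]
Since $\sum\kappa_jD_j$ is ample, we have $\log2q(u)\ll\log V$ on $\cS$.

For each $g\in\cG$ the forms $F_i$ define an ideal of $gZ\cap U$ in $\QQ[u]$. By the hypothesis on the codimension, it contains two non-zero polynomials $f_1,f_2\in\ZZ[u]$ that are coprime over $\QQ$. If $v=p$ and $gx\in\ZZ_p^n$, or if $v=\infty$ and $gx\in\cF$, it follows that
\begin{equation}\label{compare}
\max_{i=1,2}|f_i(gx)|_v\le C_v\exp(-\lambda_v(x)),
\end{equation}
where $C_v=1$ for almost all $v$.

We shall also use a standard estimate. For any non-zero $f\in\ZZ[u]$ there exists $c_f>0$ such that
\begin{equation}\label{sublevel}
\operatorname{vol}\{u\in\ZZ_p^n:|f(u)|_p\le\ve\}\ll_f\ve^{c_f},
\end{equation}
uniformly in $p$, and similarly on bounded subsets of $\RR^n$. To see this, make a unimodular substitution so that $u_1^{\deg f}$ occurs in $f$, and factor $f$ as a polynomial in $u_1$.

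\section{The geometric sieve for flag varieties: orbits}

We must now show that most points of $\cS$ are sufficiently irrational. The reason is that a character of $U$ has a pole along some $D_j$. The same fact is exploited by Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}, in their proof of Manin's conjecture for compactifications of solvable groups.

\begin{lemma}\label{count}
We have
\[
\sum_{u\in\cS}\frac{q(u)}{\varphi(q(u))}\ll V.
\]
Moreover, for $Q\ge1$, the number of $u\in\cS$ which are not $Q$-irrational is $O(Q^{O(1)}VB_{\min}^{-\eta})$.
\end{lemma}

\begin{proof}
For $u\in U(\QQ_p)$ define $\e(u)=(e_1,\dots,e_r)$ by $p^{e_j}=\max_{f\in\Lambda_j}|f(u)|_p$. Write $\|\e\|=\sum e_j$, and put
\[
\tau_p(\e)=p^{-\sum\kappa_je_j}\operatorname{vol}\{u\in U(\QQ_p):\e(u)=\e\}.
\]
We always have $\tau_p(\mathbf0)\ge1$. For large $p$ the set $\e(u)=\mathbf0$ is $\ZZ_p^n$, and equality holds.

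Consider a chart $z=gu$ with $g\in\cG$, and let $\psi_j\in\ZZ[z]$ be a primitive equation for $gD_j\cap U$. The functions $\psi_jf$, for $f\in\Lambda_j$, are polynomials in $z$ without a common zero. The form $du$ is a constant multiple of $\prod\psi_j^{-\kappa_j}dz$. Hence for $z\in\ZZ_p^n$ we have
\[
p^{-e_j}\asymp|\psi_j(z)|_p,\qquad p^{-\sum\kappa_je_j}\,du\asymp dz,
\]
with equality for large $p$. These charts cover $X(\QQ_p)$.

The polynomial $\prod\psi_j$ is square-free, and so has $O(p^{2n-2})$ zeros modulo $p^2$. Together with \eqref{sublevel}, this shows that there exists $c_1>0$ with
\begin{equation}\label{tau2}
\tau_p(\e)\ll\min(p^{-2},p^{-4c_1\|\e\|})\le p^{-3/2-c_1\|\e\|}\qquad(\|\e\|\ge2).
\end{equation}
Let $\mathbf1_j$ be the $j$th unit vector, and let $\nu_j(d)$ be the number of ideals of norm $d$ in the field of constants of $D_j$. The Lang--Weil estimate for $D_j$ gives
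\begin{equation}\label{tau1}
\tau_p(\mathbf1_j)\le\nu_j(p)p^{-1}+O(p^{-3/2}).
\end{equation}

By strong approximation, $\Gamma\backslash U(\QQ)$ is the restricted product of the sets $\ZZ_p^n\backslash U(\QQ_p)$, and each local coset has volume $1$. The sum of $q(u)/\varphi(q(u))$ over the points $u\in\cF\cap\QQ^n$ with prescribed values $q_j(u)=q_j$ is therefore
\[
b(\mathbf q)\prod_jq_j^{\kappa_j-1},\qquad b(\mathbf q)=\prod_pb_p\big(v_p(q_1),\dots,v_p(q_r)\big).
\]
Here $b_p(\e)\le(1-1/p)^{-1}p^{\|\e\|}\tau_p(\e)$. We also have $b_p(\mathbf0)\ge1$, with equality for large $p$.

Define $b^*$ in the same way as $b$, but with $b_p(\mathbf1_j)$ replaced by $\max(0,b_p(\mathbf1_j)-\nu_j(p))$ for each $j$. Comparing local factors, we find that
\[
b(\mathbf q)\le\sum_{d_1\mid q_1,\dots,d_r\mid q_r}b^*(\mathbf d)\prod_j\nu_j(q_j/d_j).
\]
By \eqref{tau2} and \eqref{tau1}, for small $\eta$ we have
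\begin{equation}\label{converge}
\sum_{\mathbf d}b^*(\mathbf d)(d_1\cdots d_r)^{\eta-1}=\prod_p\big(1+O(p^{-5/4})\big)\ll1.
\end{equation}
Since $\sum_{d\le Y}\nu_j(d)\ll Y$, the sum in the lemma is
\[
\ll\prod_jB_j^{\kappa_j-1}\sum_{\mathbf d}b^*(\mathbf d)\prod_j\frac{B_j}{d_j}\ll V.
\]

For the second assertion, fix $\h\ne\mathbf0$ and impose the condition $\h\cdot\bar u\in\ZZ_p$ at every prime. The non-constant function $\h\cdot\bar u$ has a pole along some $D_j$. In a chart meeting $D_j$ we can write it as $A_1(z)/A_2(z)$, where $A_1,A_2\in\ZZ[z]$ are coprime over $\QQ$ and $\psi_j\mid A_2$. We may take $A_1$ to have bounded degree and coefficients $O(|\h|)$.

Eliminating any one variable from $A_1$ and $\psi_j$ gives a non-zero polynomial with coefficients $O(|\h|^{O(1)})$. Choose a non-zero coefficient for each variable, and multiply them together. This produces a positive integer $d_0\ll|\h|^{O(1)}$ such that $A_1$ and $\psi_j$ remain coprime modulo every $p\nmid d_0$.

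If $z\in\ZZ_p^n$, $p\mid\psi_j(z)$ and $\h\cdot\bar u\in\ZZ_p$, then $p\mid A_1(z)$. For $p\nmid d_0$ this leaves $O(p^{n-2})$ residue classes. The part of $D_j$ outside the chart also has $O(p^{n-2})$ points modulo $p$. Under the new condition, therefore, $\tau_p(\mathbf1_j)\ll p^{-2}$ for $p\nmid d_0$.

We repeat the previous argument, with $\nu_j$ replaced by its restriction to the divisors of $d_0$. The bound \eqref{converge} holds uniformly in $\h$, and the sum of the new $\nu_j$ is $O(d_0)$. So the number of $u\in\cS$ with $\h\cdot\bar u\in\ZZ$ is
\[
\ll\prod_iB_i^{\kappa_i-1}\sum_{\mathbf d:\,d_j\le B_j}b^*(\mathbf d)\,d_0\prod_{i\ne j}\frac{B_i}{d_i}\ll d_0VB_j^{-\eta},
\]
where we have used $1\le(B_j/d_j)^{1-\eta}$. It remains to sum over $|\h|\le Q$.
\end{proof}

From now on we take $Q$ to be a small fixed power of $B_{\min}$, so that all but $O(VB_{\min}^{-\eta})$ points of $\cS$ are $Q$-irrational.

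\begin{lemma}\label{transfer}
Let $\mathcal E\subset\cS$. Suppose that for every $Q$-irrational $x\in\cS$ the attached random point satisfies
\[
\Prob\big(y\in\mathcal E\text{ and }q(y)=q(x)\big)\le\beta.
\]
Then $\#\mathcal E\ll V(\beta+B_{\min}^{-\eta})$.
\end{lemma}

\begin{proof}
Let $\cS_q$ be the set of $Q$-irrational $x\in\cS$ with $q(x)=q$. By \eqref{invariance}, the group $(\ZZ/q^s\ZZ)^\times$ acts on $\cS_q$ through $x\mapsto\{\delta_\rho x\}$. Hence
\[
\#(\mathcal E\cap\cS_q)=\sum_{x\in\cS_q}\frac{\#\{\rho\in(\ZZ/q^s\ZZ)^\times:\{\delta_\rho x\}\in\mathcal E\}}{\varphi(q^s)}\le\beta\sum_{x\in\cS_q}\frac q{\varphi(q)}.
\]
We sum over $q$ and apply Lemma \ref{count}.
\end{proof}

We can now prove Theorem \ref{T2}. The bound $O(V)$ follows from Lemmas \ref{charts} and \ref{count}, and allows us to assume that $M$ is large. Suppose that $\lambda_p(x)>0$ with $p>M$. By Lemma \ref{charts} and \eqref{compare}, there exists $g\in\cG$ such that $u=gx$ lies in $\cS$, with $p\nmid q(u)$ and $f_1(u)\equiv f_2(u)\equiv0\pmod p$. Lemmas \ref{main} and \ref{transfer} give the required bound for the number of such $u$.

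For Theorem \ref{T1}, recall that $H\asymp\prod H_j^{\kappa_j}$ and $H_j\gg1$. When $r=1$ the result is immediate from Theorem \ref{T2}. When $r\ge2$ we let the $B_j$ run over powers of $2$ with $V\ll B$. Each choice contributes
\[
\ll\frac V{M\log M}+V\sum_j\min\Big(1,\frac{\log B}{B_j^\eta}\Big).
\]
The sum of $V$ over all choices is $O(B(\log B)^{r-1})$, and the sum with one $B_j$ fixed is $O(B(\log B)^{r-2})$. Since
\[
\sum_{i\ge1}\min(1,2^{-i\eta}\log B)\ll\log\log B,
\]
the theorem follows.

\section{Proof of Theorem \ref{T3}}

We have $\Gcd_Z(x)\ll H(x)^{O(1)}$ for $x\notin Z$, by the product formula. We may therefore assume that $T$ is large and that $T\ll B^{O(1)}$. We take $V\asymp B$, so that $Q$ has the order of a fixed power of $B$. Put $T_1=\lfloor T^\ve\rfloor$, with $\ve>0$ small enough that $T_1^2\le Q^c$.

For $g\in\cG$ and $u\in\cS$, let $d_g(u)$ be the largest integer coprime to $q(u)$ which divides the numerators of $f_1(u)$ and $f_2(u)$, with the value $\infty$ if both vanish. Recall that $f_1,f_2$ depend on $g$. By Lemma \ref{charts} and \eqref{compare},
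\[
\Gcd_Z(x)\ll\prod_{g\in\cG:\,gx\in\cF}d_g(gx)\max(1,|f_1(gx)|^{-1}).
\]
Suppose that $\Gcd_Z(x)\ge T$. If $\ve$ is small enough, there exists $g$ for which $u=gx\in\cS$ has $|f_1(u)|<1/T_1$ or $d_g(u)>T_1$. Thus one of the following holds:
\begin{enumerate}
\item[(a)] $|f_1(u)|<1/T_1$;
\item[(b)] $d_g(u)$ has a prime factor greater than $T_1$;
\item[(c)] $d_g(u)$ has a divisor $d$ with $T_1<d\le T_1^2$.
\end{enumerate}
In view of Lemma \ref{transfer}, it is enough to show that each of these has probability $O(T^{-\eta})$ for $u=y$, subject to $q(y)=q(x)$.

For (a) we use Lemma \ref{cells}(i) with $d=T_1$. The cells are disjoint and have volume $T_1^{-\sigma}$, and those meeting $\cF$ have diameter $O(1/T_1)$. The probability is therefore at most a constant times the volume of a bounded set on which $f_1\ll1/T_1$. This is $O(T_1^{-\eta})$, by the real form of \eqref{sublevel}.

For (b), Lemma \ref{main} gives $O(T_1^{-1}+Q^{-\eta}\log V)$, which is satisfactory.

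For (c), let $\varrho(d)$ be the proportion of residue classes modulo $d$ on which $f_1$ and $f_2$ both vanish. This function is multiplicative. As in \eqref{tau2}, there exists $c_2>0$ with $\varrho(p^e)\ll p^{-3/2-c_2e}$ for $e\ge1$. Hence $\sum\varrho(d)d^\eta$ converges for small $\eta$. By Lemma \ref{cells}(ii), the probability is
\[
\ll\sum_{d>T_1}\varrho(d)\ll T_1^{-\eta}.
\]
This completes the proof.

\section{Proof of Corollary \ref{C1}: blow-ups}\label{s:blow}

We return to a general number field, and we may suppose that $t\ge1$. The set $Z=\pi(\bigcup E_i)$ has codimension at least $2$, and $\pi$ identifies $Y\setminus\bigcup E_i$ with $X\setminus Z$. On this set we have
\[
H_L(x)^a=\frac{H(x)}{w(x)},\qquad w(x)=\prod_vw_v(x),
\]
where $\log w_v$ is a continuous local height for $\sum\theta_iE_i$. Each $E_i$ is contained in $\pi^{-1}(Z)$, so that
\[
|\log w_v|\le t\theta\lambda_v+c_v,
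\]
with $c_v=0$ for almost all $v$. We take $\theta=\eta/(2t)$, where $\eta<1$ is admissible in Theorem \ref{T3}. Then $w\ll\Gcd_Z^{\eta/2}$.

After replacing $B^a$ by $B$, we have to count the points with $H(x)\le Bw(x)$. Those with $T\le\Gcd_Z(x)<2T$ have $H(x)\ll BT^{\eta/2}$, and so there are $O(BT^{-\eta/2})$ of them. Summing over dyadic ranges, we obtain
\begin{equation}\label{tail}
\#\{x\notin Z:H(x)\le Bw(x),\ \Gcd_Z(x)\ge T\}\ll BT^{-\eta/2}\qquad(T\ge1).
\end{equation}

Let $\chi$ be a continuous non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Let $S$ consist of the infinite places and the places of residue characteristic at most $M$, where $M$ is large. Define $\Gcd_S$ and $w_S$ in the same way as $\Gcd_Z$ and $w$, using only the places in $S$.

The function $\chi(\Gcd_S/T)$ is continuous on $X(\mathbf A_k)$, and $w_S$ is continuous and positive on its compact support. Divide this support into small sets with boundary of measure zero, and apply \eqref{FMT} and \eqref{Peyre} to each. We find that
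\[
\lim_{B\to\infty}\frac1B\sum_{\substack{x\notin Z\\H(x)\le Bw_S(x)}}\chi\Big(\frac{\Gcd_S(x)}T\Big)=c_X\int\chi\Big(\frac{\Gcd_S}T\Big)w_S\,d\mu.
\]

We now let $M\to\infty$, keeping $T$ fixed. On the left, replacing $\Gcd_S$ and $w_S$ by $\Gcd_Z$ and $w$ affects only points of height $O_T(B)$ which meet $Z$ beyond $M$. By Theorem \ref{T1} the resulting error is $O_T(1/M)$ in the limit.

On the right we have
\begin{equation}\label{BC}
\mu_v\{\lambda_v>0\}\ll(\mathrm Nv)^{-2},
\end{equation}
where $\mathrm Nv$ is the size of the residue field. So almost every adelic point has $\lambda_v=0$ and $w_v=1$ for almost all $v$, and we may apply bounded convergence. Hence the limit formula holds with $\Gcd_Z$ and $w$ in place of $\Gcd_S$ and $w_S$.

Finally we let $T\to\infty$, using \eqref{tail} on the left and monotone convergence on the right. This proves the corollary, with
\[
c_L=c_X\int_{X(\mathbf A_k)}w\,d\mu.
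\]
The integral is finite, by \eqref{tail} with $T=1$. It is positive, since $w>0$ almost everywhere.

\section{Proof of Corollary \ref{C2}: purity of equidistribution}

We argue as in Poonen and Stoll \cite[Lemma~20]{PS}. With $S$ as in Section \ref{s:blow}, put
\[
\Omega_S=\prod_{v\in S}\Omega_v\times\prod_{v\notin S}X(k_v).
\]
This set has boundary of measure zero, so that \eqref{Peyre} applies to it. For large $M$, a rational point of $\Omega_S\setminus\Omega$ meets $Z$ beyond $M$. By Theorem \ref{T1} and \eqref{FMT}, such points have upper density $O(1/(M\log M))$.

The upper and lower densities of $X(k)\cap\Omega$ are therefore both
\[
\prod_{v\in S}\mu_v(\Omega_v)+O\Big(\frac1{M\log M}\Big),
\]
and we let $M\to\infty$. By \eqref{BC} the infinite product converges absolutely. It thus vanishes only if one of its factors does.

\section{Proof of Corollary \ref{C3}: local solubility}

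Put $\Omega_v=f(W(k_v))$. Since $f$ is proper, the fibre over $x\in X(k)$ has an adelic point precisely when $x\in\prod_v\Omega_v$. We check the hypotheses of Corollary \ref{C2}.

The generic fibre is geometrically integral and the fibres in codimension $1$ are split. According to \cite[Cor.~3.7]{BBL}, there is then a closed set $Z\subset X$ of codimension at least $2$ such that, for almost all $v$, every point of $X(k_v)$ whose reduction avoids $Z$ lifts to $W(k_v)$. Thus $\Omega_v\supset\{\lambda_v=0\}$ for almost all $v$.

Each $\Omega_v$ is semialgebraic, by quantifier elimination over $k_v$. Its boundary therefore lies in a proper subvariety of $X$, and has measure zero.

Lastly, $W$ is smooth and has a $k_v$-point, so that $W(k_v)$ is Zariski dense. In particular it contains a point at which $f$ is smooth. By the implicit function theorem $\Omega_v$ has non-empty interior, whence $\mu_v(\Omega_v)>0$. Corollary \ref{C3} now follows from Corollary \ref{C2}.

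\end{document}
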